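\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Cor}[Lemma]{Corollary}
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem*{ThmClosed}{Theorem \ref{thm:closed}}
\newtheorem*{ThmCusped}{Theorem \ref{thm:cusped}}
\theoremstyle{definition}
\newtheorem{Question}[Lemma]{Question}
\numberwithin{equation}{section}

\title{Torsion Growth in Aspherical 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $M$ is a closed aspherical $3$-manifold then a conjecture of L\"uck predicts that, along every residual chain of finite regular covers, the torsion in first homology grows at the exponential rate $\vol(M)/6\pi$. We disprove this using the equivariant reflection group trick. It follows that the modified conjecture, which compares $L^2$-torsion with the alternating sum of torsion growths, fails in every odd dimension at least $3$. We also show that the complement of the Borromean rings, a hyperbolic manifold of finite volume, has a residual chain of regular covers in which torsion grows subexponentially.
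\end{abstract}
\maketitle

\section{Introduction}

A \emph{residual chain} in a group $\pi$ is a descending sequence of finite index normal subgroups $\pi_i$ with trivial intersection. If $\pi$ is the fundamental group of a compact manifold $M$ we write $M_i$ for the corresponding covers, and we put
\[ t_j(M)=\log\lvert\tors H_j(M,\ZZ)\rvert .\]
L\"uck conjectured that if $M$ is closed and aspherical of dimension $2d+1$ then, for every residual chain, $t_j(M_i)/[\pi:\pi_i]$ tends to zero for $j\neq d$ and to $(-1)^d\rho^{(2)}(\widetilde M)$ for $j=d$, where $\rho^{(2)}$ is the $L^2$-torsion \cite[Conjecture 1.12(2)]{Luck13}.

Avramidi, Okun and Schreve showed that torsion need not be concentrated in one degree. They first found this to be incompatible with the Singer conjecture \cite{AOS21}, and then gave counterexamples in even dimensions at least $14$ and all dimensions at least $21$ \cite{AOS24}. They record as open the modified conjecture \cite[Conjecture 6.11]{KKL}, that for closed aspherical manifolds of odd dimension
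\begin{equation*}
\lim_{i\to\infty}\ \sum_j(-1)^j\frac{t_j(M_i)}{[\pi:\pi_i]}=\rho^{(2)}(\widetilde M).\tag{$\ast$}
\end{equation*}
Kammeyer has recently disproved the related approximation conjecture for Fuglede--Kadison determinants, with an example which does not decide the aspherical case \cite{Kammeyer}.

For orientable $3$-manifolds the two conjectures agree. By a theorem of L\"uck and Schick \cite{LuckSchick} they say that
\begin{equation*}
\lim_{i\to\infty}\frac{t_1(M_i)}{[\pi:\pi_i]}=\frac{\vol(M)}{6\pi},\tag{$\ast\ast$}
\end{equation*}
where $\vol(M)$ is the total volume of the hyperbolic pieces of $M$. L\^e proved that the upper limit is at most $\vol(M)/6\pi$, also when $M$ has toroidal boundary \cite{Le18}. We show that $(\ast\ast)$ is false.

\begin{ThmClosed}
There is a closed orientable aspherical $3$-manifold $M$ with $\vol(M)>0$, and a residual chain in $\pi=\pi_1M$, such that
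\[\limsup_{i\to\infty}\frac{t_1(M_i)}{[\pi:\pi_i]}\le\frac45\cdot\frac{\vol(M)}{6\pi}.\]
\end{ThmClosed}

Products with surfaces then violate $(\ast)$ in every odd dimension at least $3$ (Corollary \ref{cor:products}). If cusps are allowed, the manifold may be taken hyperbolic and the growth rate may be taken to be zero.

\begin{ThmCusped}
Let $N$ be the exterior of the Borromean rings. There is a residual chain in $G=\pi_1N$ such that $t_1(N_i)/[G:G_i]\to0$.
\end{ThmCusped}

Brock and Dunfield constructed hyperbolic homology spheres converging to hyperbolic space in the sense of Benjamini and Schramm, but these are not covers of a fixed manifold. Their computations also suggested that a positive first Betti number can suppress torsion \cite{BrockDunfield}, and this is the effect we use. In a long cyclic cover of $N$, the torsion is generated by one cross-section, up to a negligible error. Each boundary torus imposes a few relations on these generators, and we choose the cover so that a short stretch of it already imposes a set of relations of full rank.

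To close up $N$ we use the equivariant reflection group trick of Davis and Leary \cite{DavisLeary}. St.~John-Green used this trick to build Bredon--Poincar\'e duality groups $\Gamma\rtimes G$, with $\Gamma$ a Coxeter group, whose fixed point data are prescribed by a representation of $G$ \cite[\S5]{SJG}. We work with a three-dimensional group of the same form and prescribe fixed point data in its finite quotients. In a definite proportion of their representations, all the mirrors which carry homology belong to a single reflection. The eigenspaces of that reflection separate the homology of the closed manifold into that of $N$ and that of $(N,\partial N)$, and both have little torsion.

The manifold of Theorem \ref{thm:closed} contains essential tori. Our results do not bear on the conjecture of Bergeron and Venkatesh on congruence covers \cite{BV}, nor on whether \emph{some} chain satisfies $(\ast\ast)$. The following also remains open.

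\begin{Question}
Does $(\ast\ast)$ hold for every residual chain when $M$ is closed and hyperbolic?
\end{Question}

\section{A Review of Torsion and Mahler Measure}\label{sec:review}

Let $Z$ be a finitely generated free Abelian group, written multiplicatively, and let $R=\ZZ Z$. The \emph{Mahler measure} $m(f)$ of a non-zero element of the fraction field of $R$ is the mean of $\log|f|$ over the torus of unitary characters of $Z$. It satisfies $m(fg)=m(f)+m(g)$, and $m(f)\ge0$ for $f\in R$. For a finitely generated torsion $R$-module $X$ put
\[ m(X)=\sum_f \operatorname{length}(X_{(f)})\,m(f),\]
where $f$ runs over the prime elements of $R$ up to units. This is additive in short exact sequences, so it does not increase on passing to a subquotient. If a module $X$ is presented by a matrix of rank $\rho$ then $m(\tors X)$ is the measure of the greatest common divisor of the $\rho\times\rho$ minors. For $R$-modules, $\tors$ will always mean $R$-torsion.

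Let $S$ be the multiplicative set generated by the elements $x-1$ with $1\neq x\in Z$. These have measure zero, so $m(X)$ depends only on $S^{-1}X$.

\begin{Theorem}[L\^e \cite{Le14}]\label{thm:le}
If $X$ is a finitely generated $R$-module, and $c_l$ is the order of the torsion subgroup of the Abelian group $\ZZ[Z/Z^l]\otimes_RX$, then
\[\limsup_{l\to\infty}\frac{\log c_l}{[Z:Z^l]}\le m(\tors X).\]
\end{Theorem}

If $Y$ is a free cocompact $Z$-CW complex, we may apply this to the cokernel of the second differential to obtain
\begin{equation}\label{eq:le}
\limsup_{l\to\infty}\frac{t_1(Y/Z^l)}{[Z:Z^l]}\le m(\tors H_1Y).
\end{equation}

For the rest of this section $\Omega$ is a group containing $Z$ as a normal subgroup of finite index, $A$ is a finite Abelian normal subgroup of $\Omega$, and $e\in\QQ A$ is an idempotent which is central in $\QQ\Omega$. The element $\eps=|A|e$ lies in $\ZZ A$ and is fixed by the involution $g\mapsto g^{-1}$. We write $\tr e$ for the coefficient of $1$ in $e$, which is the proportion of characters of $A$ not vanishing on $e$. Given a homomorphism $\pi_1Y\to\Omega$, let $Y_\Omega=\Omega\times_{\pi_1Y}\widetilde Y$. This is a disjoint union of copies of the cover corresponding to the kernel.

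\begin{Lemma}\label{lem:duality}
If $Y$ is a compact orientable $3$-manifold then
\[m(\eps\tors H_1(Y_\Omega))=m(\eps\tors H_1(Y_\Omega,\partial Y_\Omega)).\]
\end{Lemma}
\begin{proof}
Up to the involution, Poincar\'e duality identifies $H_1(Y_\Omega)$ with the second cohomology of $\operatorname{Hom}_R(C_*(Y_\Omega,\partial Y_\Omega),R)$. Over each discrete valuation ring $R_{(f)}$, the torsion of the latter is dual to the torsion of $H_1(Y_\Omega,\partial Y_\Omega)$, by the universal coefficient theorem. These identifications respect $\eps$, and the involution preserves Mahler measure.
\end{proof}

We need a version of L\^e's upper bound \cite{Le18} for a part of the regular representation. The proof uses the usual semicontinuity of determinants.

\begin{Lemma}\label{lem:upper}
Let $M$ be a closed orientable aspherical $3$-manifold, let $\psi:\pi_1M\to\ZZ$ be non-zero and let $\eta>0$. There is a finite set $F\subseteq\pi_1M\setminus\{1\}$ with the following property. For any $\Omega$, $Z$, $A$, $e$ as above, if $\pi_1M\to\Omega$ sends no element of $F$ into $A$, and sends all elements outside $\ker\psi$ to elements of infinite order, then
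\[m(\eps\tors H_1(M_\Omega))\le\Big(\frac{\vol(M)}{6\pi}+\eta\Big)(\tr e)\,[\Omega:Z].\]
\end{Lemma}
\begin{proof}
A Heegaard splitting gives a cell structure with one $0$-cell and one $3$-cell, in which $\partial_1$ has entries $g_i-1$ and $\partial_3$ has entries $h_i-1$, for two generating sets $\{g_i\}$ and $\{h_i\}$ of $\pi_1M$. We may assume that $\psi(g_1)$ and $\psi(h_1)$ are non-zero. Let $J$ be the square matrix obtained from $\partial_2$ by deleting the corresponding column and row. The operators $g_1-1$ and $h_1-1$ are weak isomorphisms of Fuglede--Kadison determinant $1$. Since $\widetilde M$ is $L^2$-acyclic with $\rho^{(2)}(\widetilde M)=-\vol(M)/6\pi$, it follows that $J$ is a weak isomorphism with $\log\det J=\vol(M)/6\pi$, see \cite{LuckSchick} and \cite[Chapter 4]{Luck02}. Also $g_1-1$ and $h_1-1$ are invertible in $S^{-1}\ZZ\Omega$, so $J$ presents $S^{-1}H_1(M_\Omega)$.

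Assume $e\ne0$, and let $I=e\ZZ\Omega$ and $I^*=\ZZ\Omega\cap e\QQ\Omega$. These are mutually dual free $R$-modules of rank $d=(\tr e)[\Omega:Z]$. The matrix $J$ has the same rank $\rho$ on both; let $f$ and $f'$ be the greatest common divisors of the $\rho\times\rho$ minors. Multiplication by $\eps$ on $\ZZ\Omega$ factors through each of $I$ and $I^*$, so
\[m(\eps\tors H_1(M_\Omega))\le\min\{m(f),m(f')\}.\]
The matrix of $J^*$ on $I$ is the conjugate transpose of that of $J$ on $I^*$. By the Cauchy--Binet formula, $f\overline{f'}$ therefore divides the sum of the principal $\rho\times\rho$ minors of $JJ^*$ on $I$. At almost every character of $Z$ this sum is the product of the non-zero eigenvalues of $JJ^*$. Let $\lambda$ be the counting measure of the eigenvalues, averaged over the characters and divided by $d$. For $0<u<1$ we obtain
\[\frac{m(f)+m(f')}{d}\le\int\log(x+u)\,d\lambda(x)+\lambda(\{0\})\log\frac1u .\]

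The support of $\lambda$ lies in an interval depending only on $J$, and an element of $\Omega\setminus A$ has mean trace zero on $I$. So, if $F$ is large, any given number of moments of $\lambda$ agree with those of the spectral measure $\lambda_\infty$ of $JJ^*$ over $\ell^2(\pi_1M)$. Thus $\lambda\to\lambda_\infty$ weakly as $F$ increases, and $\lambda(\{0\})\to0$ because $\lambda_\infty(\{0\})=0$. To finish, choose $u$ with $\int\log(x+u)\,d\lambda_\infty<2\log\det J+\eta$ and then choose $F$.
\end{proof}

\section{Preliminary Observations}\label{sec:prelim}

Let $\Sigma$ be a torus with one boundary component, and let $c_0$ and $c_1$ be simple closed curves in $\Sigma$ crossing once. For $r\in\{2,4\}$, let $N$ be obtained from $\Sigma\times\RR/r\ZZ$ by removing open tubular neighbourhoods of the curves $c_{j\bmod2}\times\{j\}$ for $j\in\ZZ/r$. If $r=2$ then $N$ is the exterior of three disjoint coordinate circles in the $3$-torus, which is the exterior of the Borromean rings. If $r=4$ it is a double cover of this. In both cases the interior of $N$ is hyperbolic of finite volume \cite{Thurston}.

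Choose a base point in $\partial\Sigma$. The part of $N$ between the levels $j\pm\frac12$ is homotopy equivalent to two copies of $\Sigma$ glued along the complement of $c_{j\bmod 2}$. Writing $[g,h]=ghg^{-1}h^{-1}$, van Kampen's theorem gives
\[G=\pi_1N=\big\langle\, y,\ \gamma_j\ (j\in\ZZ)\ :\ [\gamma_{j-1},\gamma_j]=[\gamma_{j+1},\gamma_j],\ \ y\gamma_jy^{-1}=\gamma_{j+r}\,\big\rangle .\]
The torus at level $j$ has fundamental group $P_j=\langle\gamma_j,\mu_j\rangle$, where $\mu_j=\gamma_{j-1}^{-1}\gamma_{j+1}$, and the group of the remaining boundary torus contains $y$. Let $K$ be the normal subgroup generated by the $\gamma_j$. We abbreviate $\gamma_0,\mu_0,P_0$ to $\gamma,\mu,P$. An index $j$ is \emph{marked} if $r$ divides $j$, and a boundary component of a cover of $N$ is \emph{marked} if it lies over the torus at level $0$.

A quotient of $G$ has \emph{slope} $a$, where $a$ is a positive integer, if $\mu=\gamma^a$ holds in it. The next lemma shows that there are enough quotients with a slope.

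\begin{Lemma}\label{lem:separate}
Let $D$ be a finite quotient of $G$ with a slope and let $1\ne g\in G$. There is a quotient $E$ of $G$, with a free Abelian normal subgroup $E'$ of finite index, such that:
\begin{enumerate}
\item $D$ and $E$ have a common slope.
\item $g$ is non-trivial in $E/E'$.
\item If $g\notin P$ then in $E$ it does not commute with $\gamma^l$ for any $l\neq0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The quotient $D$ has arbitrarily large slopes $a$. Let $G_a=G/\langle\langle\mu^{-1}\gamma^a\rangle\rangle$. By Thurston's Dehn filling theorem \cite{Thurston}, for large $a$ this is the group of a cusped hyperbolic $3$-manifold of finite volume, in which $\gamma$ is loxodromic and any given non-trivial element of $G$ survives. The centraliser of $\gamma$ in $G$ is $P$. So we may assume that $g$ survives, and that $[g,\gamma]$ does too if $g\notin P$.

In the latter case the axes of $\gamma$ and $g\gamma g^{-1}$ have no common endpoint, so for some $l$ the elements $\gamma^l$ and $g\gamma^lg^{-1}$ freely generate a Schottky group. Geometrically finite subgroups of $G_a$ are retracts of finite index subgroups, by work of Wise and of Chesebro, DeBlois and Wilton \cite{Wise,CDW}. Hence these two elements are linearly independent in the rational homology of a finite index subgroup $G'$ of $G_a$. If $g\in P$ let $G'=G_a$.

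By residual finiteness, $G'$ contains a finite index normal subgroup $G''$ of $G_a$ with $g\notin G''$. Let $E'$ be $H_1(G'')$ modulo torsion, and let $E$ be the quotient of $G_a$ by the kernel of $G''\to E'$.
\end{proof}

\section{Manifolds with Cusps}\label{sec:cusps}

Throughout this section $D$ is a finite quotient of $G$ of slope $a$, in which $y$ has order $h$. We fix $k\geq1$ such that $\gamma_j^k=1$ in $D$ for all $j$, and a divisor $k_0$ of $k$. We also fix an Abelian normal subgroup $A$ of $D$ and an idempotent $e\in\QQ A$ which is central in $\QQ D$, and put $\eps=|A|e$.

\subsection{Long Covers}

Let $n\ge2$ be a multiple of $h$. Let $L$ be the Abelian group with generators $x_j$, for $j\in\ZZ/rn$, and relations
\begin{equation}\label{eq:weights}
x_j^{k_0}=1,\qquad x_{j+1}=x_{j-1}x_j^a\qquad\text{for marked }j .
\end{equation}
Let $\ZZ$ act on $L$ by $x_j\mapsto x_{j+r}$ and put
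\[\Omega=D\times(L\rtimes\ZZ),\qquad Z=L^{k_0}\times n\ZZ .\]
Then $Z$ is free Abelian, normal and of finite index in $\Omega$. Map $G$ to $\Omega$ by the quotient map on the first factor and by $\gamma_j\mapsto x_j$, $y\mapsto1\in\ZZ$ on the second. The image has slope $a$, and $y^n$ maps to a generator $t$ of $n\ZZ$. Write
\[\Lambda=S^{-1}\ZZ\Omega,\qquad\Lambda_0=S^{-1}\ZZ[D\times L\times n\ZZ],\qquad \sigma_j=1+\gamma_j+\dots+\gamma_j^{k-1}.\]
If $j$ is marked then $\gamma_j^k=1$ in $\Omega$. Otherwise $\gamma_j^k$ is a non-trivial element of $Z$, and $\gamma_j-1$ has the inverse $\sigma_j/(\gamma_j^k-1)$ in $\Lambda_0$. For even $j$ define $T_j\in\Lambda_0$ by
\[T_j=\begin{cases}
1-(\gamma_j-1)(\gamma_{j+1}-1)^{-1}\gamma_{j-1}(1+\gamma_j+\dots+\gamma_j^{a-1})&\text{if $j$ is marked,}\\
(\gamma_j-1)(\gamma_{j+1}-1)^{-1}(\gamma_{j-1}-1)(\gamma_j-1)^{-1}&\text{otherwise.}
\end{cases}\]
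For $i\geq 0$ let $T^{(i)}=T_{ri-2}\cdots T_2T_0$, with $T^{(0)}=1$, and let $\phi_i=\sigma_{ri}T^{(i)}$.

\begin{Lemma}\label{lem:transfer}
The module $X=S^{-1}H_1(N_\Omega,\partial N_\Omega)$ has an element $w$ such that:
\begin{enumerate}
\item $\phi_iw=0$ for all $i\geq0$, and $(t-T^{(n)})w=0$.
\item $X/\Lambda_0w\cong S^{-1}\ZZ[\Omega/\langle\gamma\rangle]$, which is free over $S^{-1}R$ of rank at most $[\Omega:Z]/k_0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The unmarked boundary tori have infinite image in $\Omega$, so their homology vanishes on inverting $S$. In particular we may ignore the torus $\partial\Sigma\times\RR/r\ZZ$. Hence $X=\Lambda\otimes_{\ZZ G}\Delta$, where $\Delta$ is the kernel of the augmentation $\bigoplus_{j=0}^{r-1}\ZZ[G/P_j]\to\ZZ$.

For $j\in\ZZ$ let $v_j$ be the basis element with stabiliser $P_j$, so that $yv_j=v_{j+r}$, and let $d_j=v_{j+1}-v_j$. The $d_j$ generate $\Delta$, since modulo them the $v_j$ become a single element fixed by all the generators of $G$. From $\gamma_{j+1}v_j=\gamma_{j-1}v_j$ we get
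\[(\gamma_{j+1}-1)d_j+(\gamma_{j-1}-1)d_{j-1}=0 .\]
For even $j$ put $w_j=(\gamma_j-1)d_j$ and $u_j=d_{j-1}+d_j$. The relations just found give
\begin{align*}
w_{j-2}&=-(\gamma_j-1)d_{j-1},\\
(\gamma_{j+1}-1)u_j&=\gamma_{j-1}(\mu_j-1)d_{j-1},\\
w_j&=w_{j-2}+(\gamma_j-1)u_j .
\end{align*}
Eliminate $d_{j-1}$ and $u_j$, using $\mu_j=\gamma_j^a$ if $j$ is marked and the inverse of $\gamma_j-1$ if it is not. The result is $w_j=T_jw_{j-2}$. If $j$ is marked, the first equation also gives $\sigma_jw_{j-2}=0$. Set $w=w_{-2}$. Then $y^iw=w_{ri-2}=T^{(i)}w$, which proves (1) and shows that $\Lambda w=\Lambda_0w$.

In $X/\Lambda w$ all the $w_j$ and $u_j$ vanish, as does $d_{j-1}$ for unmarked even $j$. So this quotient is generated by $d_{-1}$, which is fixed there by $\gamma$. The boundary map to the zeroth homology $S^{-1}\ZZ[\Omega/\langle\gamma\rangle]$ of the marked boundary kills $w$ and sends $d_{-1}$ to the trivial coset, so it induces an isomorphism. Finally, $\gamma$ has finite order at least $k_0$ in $\Omega$.
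\end{proof}

\subsection{The Defect}

A \emph{weighting} is a sequence of complex numbers $x_j$, for $j\ge-1$, which satisfies \eqref{eq:weights} and has $x_j^k\neq1$ for unmarked $j$. The value $0$ is allowed at unmarked indices. A weighting is determined by its marked values and its \emph{free parameters}. If $r=2$ the only free parameter is $x_{-1}$, and if $r=4$ they are the $x_j$ with $j\equiv2,3\bmod4$.

Given a weighting, substitute $x_j\gamma_j\in\CC D$ for $\gamma_j$ in the formulae for $\sigma_j$, $T_j$ and $\phi_i$, and let the results act on $V=e\CC D$ from the left. They are rational functions of the free parameters. Each $T_j$ is invertible, because the identity $\det(1-BC)=\det(1-CB)$ in the marked case, and conjugation in the other, give
\[\det T_j=\det(x_{j-1}\gamma_{j-1}-1)/\det(x_{j+1}\gamma_{j+1}-1).\]
The \emph{defect} $\delta$ is the minimum, over all weightings and all $\ell$, of
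\[\frac1{|D|}\dim\bigcap_{i<\ell}\ker\phi_i .\]

\begin{Prop}\label{prop:small}
There is a constant $C$, depending only on $A$ and $e$, such that
\[\limsup_{n\to\infty}\frac{m(\eps\tors H_1(N_\Omega,\partial N_\Omega))}{[\Omega:Z]}\le C\delta\log(2ak).\]
\end{Prop}
\begin{proof}
Let $d=|D|\,[L:L^{k_0}]$, so that $[\Omega:Z]=nd$, and fix $\ell<n$. By Lemma \ref{lem:transfer}, $\eps\tors X$ is a subquotient of
\[Y=\eps\Lambda_0\Big/\Big(\sum_{i<\ell}\eps\Lambda_0\phi_i+\eps\Lambda_0(t-T^{(n)})\Big).\]
A $\ZZ$-basis of $\eps\ZZ A$, multiplied by coset representatives for $A$ in $D$ and for $L^{k_0}$ in $L$, gives a basis of $\eps\Lambda_0$ over $S^{-1}R$ with at most $d$ elements. Let $s$ be the corank of the matrix formed by the rows of all the $\phi_i$ with $i<\ell$. The matrix of $t-T^{(n)}$ is non-singular, since $T^{(n)}$ does not involve $t$. So $Y$ is torsion, and its presentation has a non-zero maximal minor $f$ which uses $s$ rows of $t-T^{(n)}$ and otherwise rows of the $\phi_i$. We have $m(Y)\le m(f)$.

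At any unitary character of $Z$, a group element acts in our basis by a block monomial matrix, whose norm is bounded in terms of $A$ and $e$. Also $\log^+(1/|x-1|)$ has mean at most $1$ for every $1\neq x\in Z$. Therefore the means of $\log^+\|T_j\|$ and $\log^+\|\sigma_j\|$ are at most a constant multiple of $\log(2ak)$. Hadamard's inequality now gives
\begin{equation}\label{eq:hadamard}
\frac{m(f)}{nd}\le C\log(2ak)\Big(\frac\ell n+\frac sd\Big).
\end{equation}

It remains to estimate $s$. A Haar random unitary character of $L$ is almost surely a weighting. The codimension of a left ideal of the semisimple algebra $V$ is the dimension of its right annihilator, so $s/d$ is the expected value of $\dim\bigcap_{i<\ell}\ker\phi_i/|D|$. The first $n-1$ marked values of the character are independent and uniform among the $k_0$-th roots of unity. Given these, the free parameters occurring in the $\phi_i$ are independent and uniform on the circle.

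Choose a weighting and a multiple $\ell_0$ of $h$ which realise $\delta$. Take $\ell$ to be a multiple of $\ell_0$, and divide the first $\ell$ marked indices into blocks of $\ell_0$. Suppose that on some block the character has the same marked values as the first $\ell_0$ of the chosen weighting. The images of the $\gamma_j$ in $D$ have period $rh$, the $T_j$ are invertible, and a matrix of rational functions has its greatest rank almost everywhere. Hence the $\phi_i$ from that block alone almost surely have a common kernel of dimension at most $\delta|D|$. This shows that
\[s/d\le\delta+(1-k_0^{-\ell_0})^{\ell/\ell_0}.\]
Substitute this in \eqref{eq:hadamard}, let $n\to\infty$, and then let $\ell\to\infty$.
\end{proof}

\begin{Theorem}\label{thm:cusped}
Let $N$ be the exterior of the Borromean rings. There is a residual chain in $G=\pi_1N$ such that $t_1(N_i)/[G:G_i]\to0$.
\end{Theorem}
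\begin{proof}
Here $r=2$. List the non-trivial elements of $G$ as $g_1,g_2,\dots$ and let $G_0=G$. Suppose that $G/G_{i-1}$ is finite and has a slope. By Lemma \ref{lem:separate} it is a quotient of a finite quotient $D$ of $G$ which has a slope and in which $g_i$ survives. Take $A=1$, $e=1$ and $k_0=k=|D|$.

For a weighting with $x_{-1}=0$ every $T_j$ is the identity. Let the marked values at multiples of $2h$ run through all the $k$-th roots of unity $\zeta$. The corresponding $\phi_i$ are $\sum_{l<k}\zeta^l\gamma^l$, and their sum over $\zeta$ is $k$. So the defect is zero.

By Proposition \ref{prop:small} and Lemma \ref{lem:duality} we can choose $n$ with $m(\tors H_1N_\Omega)<[\Omega:Z]/i$. By \eqref{eq:le} there is an $l$ with $t_1(N_\Omega/Z^l)<[\Omega:Z^l]/i$. Let $G_i$ be the kernel of $G\to\Omega/Z^l$. Since $N_\Omega/Z^l$ is a disjoint union of copies of $N_i$, we have $t_1(N_i)<[G:G_i]/i$. Moreover $G_i\le G_{i-1}$, $g_i\notin G_i$, and $G/G_i$ has a slope.
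\end{proof}

\section{The Reflection Group Trick}\label{sec:reflection}

From now on $r=4$. We need the case of the trick in which the mirrors are disjoint; see \cite{DavisLeary} or \cite[Chapter 11]{Davis} for the general construction. Let $\Theta$ be the $G$-set of boundary components of $\widetilde N$, and let $\Gamma$ be the free product of groups $\langle s_B\rangle$ of order two, for $B\in\Theta$. Form $\mathcal U$ from $\Gamma\times\widetilde N$ by identifying $(g,x)$ with $(gs_B,x)$ for $x\in B$. This is a contractible $3$-manifold on which $\Gamma\rtimes G$ acts properly and cocompactly. The non-trivial finite subgroups are generated by reflections and have planes as their fixed sets. In the terminology of \cite{SJG}, $\Gamma\rtimes G$ is thus a Bredon--Poincar\'e duality group of dimension $3$ with $\mathcal V=\{2\}$.

Let $\Gamma^+$ be the subgroup of words of even length, and put
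\[\pi=\Gamma^+\rtimes G,\qquad M=\mathcal U/\pi .\]
Then $M$ is the double of $N$. It is closed, orientable and aspherical, and $\vol(M)=2\vol(N)>0$.

The doubles of the covers of $N$ do not form a residual chain, because in such a chain distinct reflections must eventually be separated. We deal with this by making all but one of the reflections invisible to homology.

\subsection{Selecting a Reflection}

Suppose that $z$ is an element of a finite group, whose conjugates generate an Abelian subgroup $A$. A character of $A$ \emph{selects} a conjugate $z'$ of $z$ if it is trivial on $z'$ and on no other conjugate.

\begin{Lemma}\label{lem:select}
Let $E_1,\dots,E_i$ be quotients of $G$ with slopes, and let $E_l'\trianglelefteq E_l$ be free Abelian of finite index. Let $D'$ be a finite quotient of $G$ with a slope, through which every $G\to E_l/E'_l$ factors, and let $k_1$ be the order of $\gamma$ in $D'$. Let $Q\le G$ consist of the elements which commute with $\gamma^{k_1}$ in every $E_l$. Then $G\to D'$ factors through a finite quotient $D''$ with a slope, in which $z=\gamma^{k_1}$ satisfies:
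\begin{enumerate}
\item The conjugates of $z$ generate an Abelian group $A$.
\item Every element of $G$ which centralises $z$ in $D''$ lies in $Q$.
\item At least one fifth of the characters of $A$ select a conjugate of $z$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $a'$ and $a_l$ be slopes of $D'$ and $E_l$. Let $b$ be the image of $\gamma^{k_1}$ in $\prod E'_l$. Its $G$-orbit is finite; let $c$ be the size of its $K$-orbit. Choose distinct large primes $p_1,\dots,p_i$, not dividing $k_1$, such that the $G$-orbit of $b$ embeds in $\prod E'_l/p_lE_l'$. Let $p=p_1\cdots p_i$, and choose $a\ge1$ congruent to $a'$ modulo $k_1$ and to $a_l$ modulo each $p_l$. Let $n_1$ be a multiple of the order of $y$ in $D'$, as close as possible to $p/2c$.

Map $G$ to $(\ZZ/p)\wr(\ZZ/n_1)$, whose base has basis $f_j$ for $j\in\ZZ/n_1$, by sending $y$ to the shift, $\gamma_{4j}$ to $f_j$, $\gamma_{4j+1}$ to $af_j$, and the other generators to $0$. Let $D''$ be the image of $G$ in
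\[D'\times\prod_lE_l/p_lE_l'\times\big((\ZZ/p)\wr(\ZZ/n_1)\big).\]
Every factor has slope $a$. The conjugates of $z$ have the form $(b',k_1f_j)$ in the Abelian group $A_0=\prod E'_l/p_lE_l'\times(\ZZ/p)^{n_1}$, where $b'$ lies in the orbit of $b$, and there are $c$ of them for each $j$. This gives (1) and (2).

A uniformly random character of $A_0$ restricts to a uniformly random character of $A$. Let $\xi$ be the number of conjugates of $z$ on which it is trivial, so that $\xi$ has mean $\lambda=cn_1/p$. Two conjugates with different $j$ are both killed with probability $1/p^2$. Two distinct conjugates with the same $j$ are both killed with probability at most $1/(p\min p_l)$. Hence
\[\mathbb P(\xi=1)\ge\mathbb E\xi-\mathbb E\,\xi(\xi-1)\ge\lambda\Big(1-\lambda-\frac c{\min p_l}\Big).\]
As the primes grow, $\lambda\to1/2$ and the right hand side tends to $1/4$.
\end{proof}

Fix $D''$ as in the lemma, with slope $a$. Let $q>\max\{a,2\}$ be a prime not dividing $|D''|$. Map $G$ to the Heisenberg group of order $q^3$, with standard generators $\theta_0$ and $\theta_1$, by
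\[y\mapsto1,\qquad\gamma_{2j}\mapsto\theta_0,\qquad\gamma_{4j-1}\mapsto\theta_1,\qquad\gamma_{4j+1}\mapsto\theta_1\theta_0^a ,\]
and let $D$ be the image of $G$ in the product of this group with $D''$. It has slope $a$. Put $k_0=qk_1$ and $k=q|D''|$.

In $D$ we have $\gamma^{k_0}=(1,z^q)$. As $q$ is prime to $|A|$, the three conclusions of Lemma \ref{lem:select} hold for this element of $D$, with the same group $A$ and the same selecting characters. We now write $z$ for it and $z^D$ for its conjugacy class. For $z'\in z^D$ let $e_{z'}\in\QQ A$ be the idempotent supported on the characters which select $z'$. It is rational because this set of characters is Galois invariant. Let $e=\sum e_{z'}$, so that $\tr e\ge1/5$. This completes a set of data for Section \ref{sec:cusps}, in which $a$, $A$ and $e$ do not depend on $q$.

\begin{Lemma}\label{lem:defect}
The defect is at most $C'/q$, where $C'$ does not depend on $q$.
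\end{Lemma}
\begin{proof}
For $z'\in z^D$ let $\Pi_{z'}$ be the projection of $V=e\CC D$ onto the vectors fixed by $z'$. By the definition of $e$ we have $\sum\Pi_{z'}=1$. If $j$ is marked and $z_j=\gamma_j^{k_0}$, then the sum of the operators $\sigma_j$ over all values of $x_j$ is $k\Pi_{z_j}$.

Consider weightings together with a multiple $\ell$ of $h$ such that $x_{4\ell-1}=0$. Choose one for which $\bigcap_{i<\ell}\ker\phi_i$ has least dimension, and let $W$ be the image of this space under $T^{(\ell)}$. We may change the $x_j$ with $j\ge4\ell$ without affecting $W$. By minimality, however we do so, all later $\phi_i$ vanish on the same space.

Continue the weighting over $2h$ further marked indices, with all free parameters zero except for $x_{j-2}=x$ and $x_{j-1}=\xi$ at one marked $j>4\ell$. Write $\alpha=\gamma_{j-2}$, $\beta=\gamma_{j-1}$, $u=x_j\gamma_j$ and $\nu=1+u+\dots+u^{a-1}$. The new operators $T$ are all the identity except for three, whose product is
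\[T_{j+2}T_jT_{j-2}=(1-\xi\beta u^a)\big(1+(u-1)(1-\xi\beta u^a)^{-1}\xi\beta\nu\big)(1-x\alpha)(1-\xi\beta)^{-1}(1-x\alpha)^{-1}.\]
Let $\mathcal A\le\operatorname{End}V$ be the algebra generated by these products, for all marked $j$ and all values of $x$, $\xi$ and $x_j$. We can make any number of such continuations, and follow them with one in which all the free parameters are zero and the marked values are arbitrary. Therefore
\begin{equation}\label{eq:killed}
\Pi_{z_j}U=0\quad\text{for all marked $j$, where }U=\mathcal AW .
\end{equation}

Being finite dimensional, $\mathcal A$ contains all limits and derivatives of the products above. Let $\kappa=[\beta,\alpha]=[\beta,\gamma_j]$, which is independent of $j$ by the relations of $G$. As $\xi\to\infty$ the product tends to
\[\beta(1-x\alpha)\beta^{-1}(1-x\alpha)^{-1}=(1-x\kappa\alpha)(1-x\alpha)^{-1}.\]
Letting $x\to\infty$ shows that $\kappa\in\mathcal A$, and differentiating at $x=0$ shows that $(\kappa-1)\alpha\in\mathcal A$. The derivative of the product at $\xi=0$ is
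\[(u\beta-\beta u)\nu+x(\beta\alpha-\alpha\beta)(1-x\alpha)^{-1}.\]
The coefficient of $x$ here is $(\kappa-1)\alpha\beta$. At $x=0$ we have a polynomial in $x_j$ of degree at most $a<k_0$, which lies in $\mathcal A$ at every $k_0$-th root of unity. Its linear coefficient is $(1-\kappa)\gamma_j\beta$. Thus
\[\kappa\in\mathcal A\qquad\text{and}\qquad(\kappa-1)g\in\mathcal A\quad\text{for }g\in\{\alpha,\ \alpha\beta,\ \gamma_j\beta\}.\]

The order of $\kappa$ in $D$ is divisible by $q$, so $\ker(\kappa-1)$ has dimension at most $|D|/q$. For each $g$ just listed, $\kappa-1$ maps $U+gU$ into $U$, so $U\cap gU$ has codimension at most $|D|/q$ in $U$. If $g$ is a word of length $l$ in these elements and their inverses, the codimension is at most $l|D|/q$.

As $j$ varies the listed elements generate the image of $K$, because $\gamma_{j+1}=\beta\gamma_j^a$. So every $z'\in z^D$ is $gz_jg^{-1}$ for some marked $j$ and some such word $g$. The action on $z^D$ factors through $D''$, so the lengths of these words have a bound $l$ independent of $q$. By \eqref{eq:killed}, $\Pi_{z'}$ vanishes on $gU$, and hence has rank at most $l|D|/q$ on $U$. Summing over $z'$ gives $\dim W\le\dim U\le|z^D|\,l\,|D|/q$, and $|z^D|$ is independent of $q$.
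\end{proof}

\subsection{Homology of the Reflected Cover}

Let $\Omega$ be the group built in Section \ref{sec:cusps} from these data. Let $\bar\Gamma$ be a finite quotient of $\Gamma$ by a $G$-invariant subgroup of $\Gamma^+$. Assume that $G$ acts on $\bar\Gamma$ through $D'$, and that $Q$ fixes the image of the reflection in the boundary component with stabiliser $P$. Then $\Omega$ acts on $\bar\Gamma$, with $A$ and $Z$ acting trivially. The group $\pi$ maps to $\Omega^+=\bar\Gamma^+\rtimes\Omega$, and $M_{\Omega^+}$ is obtained from $\bar\Gamma\times N_\Omega$ by gluing along each boundary component $B$ of $N_\Omega$ with its reflection $s_B\in\bar\Gamma$.

\begin{Lemma}\label{lem:split}
Let $Y=\tors H_1(M_{\Omega^+})$ and $\eps'=|A|(1-e)$. Then
\[m(Y)\le m(\eps'Y)+2|\bar\Gamma|\,m(\eps\tors H_1(N_\Omega,\partial N_\Omega))+|\bar\Gamma|\,[\Omega:Z]\Big(\frac1n+\frac4q\Big)\log(2|A|^2).\]
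\end{Lemma}
\begin{proof}
We invert $S$ throughout, so only the marked components $B$ have homology. These are tori, and $Z$ permutes them freely. There is a short exact sequence
\[0\longrightarrow\bigoplus_B\ZZ\bar\Gamma(1-s_B)\otimes C_*(B)\longrightarrow\ZZ\bar\Gamma\otimes C_*(N_\Omega)\longrightarrow C_*(M_{\Omega^+})\longrightarrow0 .\]
Put $H=\ZZ\bar\Gamma\otimes H_1(N_\Omega)$. Let $\mathcal B^-\le\mathcal B\le H$ be the images of $\bigoplus\ZZ\bar\Gamma(1-s_B)\otimes H_1(B)$ and $\bigoplus\ZZ\bar\Gamma\otimes H_1(B)$. The zeroth homology of the left hand complex is torsion-free, so $Y=\tors(H/\mathcal B^-)$.

A marked component $B$ corresponds to a coset $g\langle\gamma\rangle$ in $\Omega$; put $z_B=gzg^{-1}\in z^D$. By Lemma \ref{lem:select}(2), $s_B$ depends only on $z_B$, and we write it as $s(z_B)$. The element $z_B$ preserves $B$ and acts trivially on $H_1(B)$. If $z'\ne z_B$ then $|A|e_{z'}$ lies in the ideal $(z_B-1)\ZZ A$, since it vanishes at every character trivial on $z_B$. It therefore annihilates the image of $H_1(B)$. So the endomorphism
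\[\theta=\sum_{z'\in z^D}s(z')\otimes|A|e_{z'}\]
of $H$, where $s(z')$ multiplies on the right, acts as $s_B\otimes\eps$ on the image of $\ZZ\bar\Gamma\otimes H_1(B)$. Since $z_B$ is constant on $A$-orbits, it follows that
\[(\eps+\theta)\mathcal B^-=0,\qquad(\eps-\theta)\mathcal B\le\mathcal B^- .\]
Hence multiplication by $2\eps$ on $H/\mathcal B^-$ factors through $H\oplus H/\mathcal B$, by way of the maps $v\mapsto((\eps+\theta)v,v)$ and $(v,v')\mapsto v+(\eps-\theta)v'$. So $2\eps^2Y$ is a subquotient of $\eps\tors H\oplus\eps\tors(H/\mathcal B)$. Now $H/\mathcal B$ embeds in $\ZZ\bar\Gamma\otimes H_1(N_\Omega,\partial N_\Omega)$, so by Lemma \ref{lem:duality}
\[m(2\eps^2Y)\le2|\bar\Gamma|\,m(\eps\tors H_1(N_\Omega,\partial N_\Omega)).\]

The kernel of $Y\to\eps'Y\oplus2\eps^2Y$ is annihilated by the integer $2|A|^2$. We count its generators over the discrete valuation ring $R_{(l)}$, for a rational prime $l$. There are at most $[\Omega:Z]/q$ orbits of marked components under $Z$. By Lemma \ref{lem:transfer}, $H_1(N_\Omega,\partial N_\Omega)$ needs at most $[\Omega:Z](1/n+1/q)$ generators, and so $H_1(N_\Omega)$ needs at most $[\Omega:Z](1/n+3/q)$. By the exact sequence above, $H_1(M_{\Omega^+})$ and its submodules need at most $|\bar\Gamma|[\Omega:Z](1/n+4/q)$. The measure of the kernel is therefore at most the last term in the statement.
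\end{proof}

\subsection{The Chain}

\begin{Theorem}\label{thm:closed}
There is a closed orientable aspherical $3$-manifold $M$ with $\vol(M)>0$, and a residual chain in $\pi=\pi_1M$, such that
\[\limsup_{i\to\infty}\frac{t_1(M_i)}{[\pi:\pi_i]}\le\frac45\cdot\frac{\vol(M)}{6\pi}.\]
\end{Theorem}
\begin{proof}
Let $M$ be the double of $N$, as above. List the non-trivial elements of $G$ as $g_1,g_2,\dots$ and let $G_0=G$. Suppose that we have chosen $E_1,\dots,E_{i-1}$, and a finite quotient $G/G_{i-1}$ with a slope through which each $G\to E_l/E_l'$ factors. Apply Lemma \ref{lem:separate} to $G/G_{i-1}$ and $g_i$ to obtain $E_i$, and let $D'_i$ be the image of $G$ in $G/G_{i-1}\times E_i/E'_i$. Then Lemma \ref{lem:select} applies; call its subgroup $Q_i$. As the $E'_l$ are torsion-free and Abelian, $Q_i$ consists of the elements which commute in each $E_l$ with some $\gamma^j$, $j\neq0$. So the $Q_i$ decrease, $Q_i$ contains $P$ and the kernel of $G\to D_i'$, and $g_i\notin Q_i$ unless $g_i\in P$.

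The $G$-set $\Theta$ is the disjoint union of $G/P$ and the sets $G/P'$, for the other boundary subgroups $P'$. Let $\Theta_i$ be its finite quotient consisting of $G/Q_i$ and the sets $D_i'/P'$. Let $\bar\Gamma_i$ be the free product of groups of order two indexed by $\Theta_i$, divided by the intersection of its subgroups of index at most $i+1$. This is a finite group satisfying the assumptions of Lemma \ref{lem:split}.

Whatever choices are made below, the kernels of the maps $\pi\to\bar\Gamma_i\rtimes D'_i$ form a residual chain. Indeed the $D'_i$ separate the elements of $G$. Each $P'$ is Abelian and is the centraliser of an element, so the $D_i'$ also separate its cosets. Hence the $\Theta_i$ separate the points of $\Theta$, and free products of finite groups are residually finite.

For a prime $q$ and an integer $n$, form $\Omega$ and $\Omega^+$ from these data, and write $d=[\Omega^+:Z]=|\bar\Gamma_i|[\Omega:Z]/2$. Apply Lemma \ref{lem:upper} to the idempotent $1-e$, with $\psi$ the composite $\pi\to G\to G/K=\ZZ$. Since $A$ has trivial image in $\bar\Gamma_i\rtimes D_i'$ and $\tr(1-e)\le4/5$, there are numbers $\eta_i\in(0,\infty]$, independent of $q$ and $n$ and tending to $0$, such that
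\[m(\eps'Y)\le\frac45\Big(\frac{\vol(M)}{6\pi}+\eta_i\Big)d .\]
Combining this with Lemma \ref{lem:split}, Proposition \ref{prop:small} and Lemma \ref{lem:defect} gives
\[\limsup_{n\to\infty}\frac{m(Y)}d\le\frac45\Big(\frac{\vol(M)}{6\pi}+\eta_i\Big)+\frac{4CC'\log(2aq|D''|)+8\log(2|A|^2)}q .\]
None of $C$, $C'$, $a$, $D''$ and $A$ depends on $q$. So we can choose $q$, then $n$, and then, by \eqref{eq:le}, an integer $l$ such that
\[\frac{t_1(M_{\Omega^+}/Z^l)}{[\Omega^+:Z^l]}\le\frac45\Big(\frac{\vol(M)}{6\pi}+\eta_i\Big)+\frac1i .\]
Let $\pi_i$ be the kernel of $\pi\to\Omega^+/Z^l$, so that the left hand side equals $t_1(M_i)/[\pi:\pi_i]$. Let $G_i$ be the kernel of $G\to\Omega/Z^l$. Then $G/G_i$ has a slope and maps onto $D_i'$, so the induction continues. Finally $\pi_i$ lies between the kernels of the maps to $\bar\Gamma_{i+1}\rtimes D'_{i+1}$ and to $\bar\Gamma_i\rtimes D'_i$, so the $\pi_i$ form a residual chain.
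\end{proof}

\section{Direct Products}

\begin{Cor}\label{cor:products}
In every odd dimension at least $3$ there is a closed aspherical smooth manifold, with $L^2$-acyclic universal cover, and a residual chain in its fundamental group for which $(\ast)$ fails.
\end{Cor}
\begin{proof}
Take $M$ and its covers $M_i$ from Theorem \ref{thm:closed}. Let $X$ be a product of closed orientable surfaces of genus two, possibly a point, and let $X_i$ be a residual chain of covers which are products of surfaces. By the product formulae \cite[Theorems 1.35 and 3.96]{Luck02}, the universal cover of $M\times X$ is $L^2$-acyclic with $L^2$-torsion $-\chi(X)\vol(M)/6\pi$. The homology of $X_i$ is free and that of $M_i$ has torsion only in degree one, so the K\"unneth formula gives
\[\sum_j(-1)^jt_j(M_i\times X_i)=-\chi(X_i)\,t_1(M_i).\]
Dividing by the degree of the cover gives $-\chi(X)\,t_1(M_i)/[\pi:\pi_i]$. Since $\chi(X)\neq0$, this does not converge to the $L^2$-torsion.
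\end{proof}

\end{document}
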